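\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Positive loops and displaceability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ideal contact boundary of $W\times\C$ carries a contractible positive loop of contactomorphisms for every Liouville manifold $W$ of positive dimension. This settles the case left open by Eliashberg-Kim-Polterovich in 2006. The factor $\C$ can be replaced by any Liouville manifold which is displaceable or has non-orderable boundary.

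We also show that, up to stabilisation by cotangent bundles of tori, non-orderability and Hamiltonian displaceability are equivalent. For arbitrary closed contact manifolds this gives a stable converse to the displacement obstruction of Eliashberg-Polterovich. Finally, all sufficiently twisted sphere bundles of complex rank at least two over closed integral symplectic manifolds are non-orderable. The proofs use neither holomorphic curves nor $h$-principles.
\end{abstract}

\maketitle

\section{Introduction}

Eliashberg and Polterovich \cite{EP} discovered in 2000 that comparing contact isotopies by the sign of their Hamiltonians yields a partial order, unless there is a contractible positive loop. Such loops have strong consequences. They produce contact squeezing, by work of Eliashberg, Kim and Polterovich \cite{EKP}. They also force the existence of closed Reeb orbits, with bounds on the period, by work of Albers, Fuchs and Merry \cite{AFM1,AFM2}. All of this is conditional on having a loop, and contractible positive loops have been hard to find. In this article we give a general construction, and show that up to stabilisation it accounts for every contact manifold which has one.

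Let $(M,\xi)$ be a cooriented contact manifold with contact form $\alpha$. A path of contactomorphisms generated by the vector field $X_t$ has contact Hamiltonian $\alpha(X_t)$. The path is \emph{positive} if this function is positive. A closed contact manifold is \emph{non-orderable} if it carries a positive loop of contactomorphisms which is contractible, and \emph{orderable} otherwise.

A \emph{Liouville manifold} is a connected exact symplectic manifold $(V,d\lambda)$ with complete Liouville flow, which contains a compact invariant set $L_V$ whose complement is the symplectisation of a closed contact manifold $\partial V$. We call $L_V$ the \emph{core} and $\partial V$ the \emph{ideal boundary}. All Liouville manifolds in this article have positive dimension. The product of two Liouville manifolds is again one, with core the product of the cores.

A compact subset of a symplectic manifold is \emph{displaceable} if some compactly supported Hamiltonian diffeomorphism maps it off itself. A Liouville manifold is called displaceable if its core is.

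\begin{thm}\label{thm:product}
Let $V$ and $W$ be Liouville manifolds. If $V$ is displaceable, or if $\partial V$ is non-orderable, then $\partial(V\times W)$ is non-orderable.
\end{thm}

Taking $V=\C$ we obtain the following.

\begin{cor}\label{cor:EKP}
The ideal boundary of $W\times\C$ is non-orderable for every Liouville manifold $W$. Equivalently, a closed contact manifold of dimension at least three is non-orderable if it is supported by an open book with trivial monodromy.
\end{cor}

\begin{rem}
Eliashberg-Kim-Polterovich \cite{EKP} proved that $\partial(W\times\C^n)$ is non-orderable for $n\ge2$, and left the case $n=1$ open. For a long time it was unknown even for the standard $S^1\times S^2=\partial(T^*S^1\times\C)$. Hedicke and Shelukhin \cite{HS} settled this example, as well as the case where $W$ is Weinstein of dimension at least four. Their proof of the latter result uses the isotropic skeleton of $W$ and the flexibility of loose Legendrians, so it does not extend to general Liouville manifolds. Their criterion \cite[Theorem 1.5]{HS} in terms of displacing the skeleton of a page also applies to $\partial(V\times\C)$ for displaceable $V$.

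For examples which are not covered by these results, let $W$ be the completion of a Liouville domain $[0,1]\times Y^{2n-1}$ with $Y$ closed and $n\ge 3$. These exist in all dimensions \cite{MNW}. Then $W\times\C$ has homology above the middle dimension and so admits no Weinstein structure. Its ideal boundary is diffeomorphic to $Y\times S^2$, and is non-orderable by Corollary \ref{cor:EKP}.

The convention $\dim W>0$ matters, since $\partial\C=S^1$ is orderable.
\end{rem}

\begin{rem}
The proof of Theorem \ref{thm:product} runs as follows. On a displaceable manifold $V$, a trick of Sikorav bounds a compactly supported flow from above by the flow of an arbitrarily smaller Hamiltonian, provided both run for a long time. Conjugating by the Liouville flow of $V$ turns this long time into an arbitrarily short one. For short times, a flow near the core of $W$ is bounded from above by a fixed number of flows supported in small balls. Each ball can be moved into the end of $W$. There the contact manifold looks like $V\times\partial W$, and the estimate from $V$ applies. In the end a Reeb flow is bounded from above by the same flow at half the speed, and this produces the loop.

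The use of short times is a one-sided version of the partition of unity argument of Entov-Polterovich-Zapolsky \cite{EPZ}. Fragmentation of contact isotopies also underlies \cite{CM} and \cite{HS}.
\end{rem}

\subsection*{Displaceability}

A Liouville filling of a non-orderable contact manifold is known to have vanishing symplectic homology \cite{AM,CCD}. The next result gives a geometric reason for this.

\begin{thm}\label{thm:displace}
If $V$ is a Liouville manifold such that $\partial V$ is non-orderable, then $V\times T^*S^1$ is displaceable.
\end{thm}

For instance, every Liouville filling of the standard sphere $S^{2n-1}$, $n\ge2$, becomes displaceable after multiplication by $T^*S^1$. By Corollary \ref{cor:EKP} the same holds for every Liouville filling of $\partial(W\times\C)$. Together with Theorem \ref{thm:product} we obtain a characterisation. We write $T^k$ for the $k$-torus.

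\begin{cor}\label{cor:stable}
For a Liouville manifold $V$ the following are equivalent.
\begin{enumerate}
\item $V\times T^*T^k$ is displaceable for some $k\ge0$.
\item $\partial(V\times T^*T^k)$ is non-orderable for some $k\ge0$.
\item $\partial(V\times T^*T^k)$ is non-orderable for all sufficiently large $k$.
\end{enumerate}
\end{cor}

\begin{proof}
If (1) or (2) holds for $k$, then Theorem \ref{thm:product} with $W=T^*T^j$, $j\geq 1$, gives (3). Clearly (3) implies (2). If (2) holds for $k$, then (1) holds for $k+1$ by Theorem \ref{thm:displace}.
\end{proof}

There is a version without fillings. Let $(N,\ker\alpha)$ be a closed connected contact manifold. We regard $N$ as the hypersurface $\{r=1\}$ in its symplectisation $SN=((0,\infty)\times N,d(r\alpha))$. The basic obstruction of Eliashberg and Polterovich \cite[Section 2.3]{EP} comes from the fact that a contractible positive loop displaces $N\times S^1$ in $SN\times T^*S^1$. It is natural to ask whether this loses information.

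To answer this we stabilise the contact manifold as well. Equip $N\times T^*T^k$ with the contact form $\alpha+\lambda_{\mathrm{can}}$. Following Uljarevi\'c \cite{U}, a compact subset of a contact manifold is \emph{immaterial} if there is a contractible loop of compactly supported contactomorphisms whose Hamiltonian is positive on that subset at all times. Thus $N$ is immaterial in itself precisely when it is non-orderable.

\begin{thm}\label{thm:general}
Let $N$ be a closed connected contact manifold and $k\ge0$.
\begin{enumerate}
\item If $N\times T^k$ is immaterial in $N\times T^*T^k$, then $N\times T^{k+1}$ is displaceable in $SN\times T^*T^{k+1}$.
\item If $N\times T^k$ is displaceable in $SN\times T^*T^k$, then $N\times T^{k+2}$ is immaterial in $N\times T^*T^{k+2}$.
\end{enumerate}
In particular, the two properties are equivalent for large $k$.
\end{thm}

Part (1) is the argument of \cite{EP}, and part (2) is the new direction.

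\begin{rem}
We do not know whether the stabilisation can be removed, that is, whether the hypothesis of (2) implies that $N$ itself is non-orderable. In Corollary \ref{cor:stable} it cannot be removed, as $V=\C$ shows. We also make no claim on the diameter of the contact Hofer metric, which is shown to be finite in some of the cases treated in \cite{HS}.
\end{rem}

\subsection*{Sphere bundles}

The method also applies to prequantisation spaces, with large curvature taking the place of the Liouville flow. Let $(Z,\omega)$ be a closed connected symplectic manifold, and let $L$ be a Hermitian line bundle whose circle bundle is a prequantisation of $\omega$. Let $E\to Z$ be a Hermitian vector bundle with a unitary connection.

The sphere bundle $S(E)$ is a circle bundle with connection over the projective bundle $\pi:\PP(E)\to Z$. Its curvature form $\sigma$ restricts to the Fubini-Study form on the fibres, with lines of area one. For large $k$ the form
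\[
\omega_k:=\sigma+k\,\pi^*\omega
\]
is symplectic, and $S(E\otimes L^k)$ is a prequantisation space of $(\PP(E),\omega_k)$. By Gray's theorem, two connections on $E$ give isomorphic contact structures once $k$ is large.

\begin{thm}\label{thm:sphere}
If $E$ has rank at least two, then $S(E\otimes L^k)$ is non-orderable for all sufficiently large $k$.
\end{thm}

Neither hypothesis can be dropped. For $E$ trivial of rank one and $Z$ a standard torus, these manifolds are orderable for all $k$, see \cite{EP}. For $E$ trivial of rank two, $Z=\C P^1$ and $k=1$, one gets the unit cotangent bundle of $S^3$, which is orderable \cite{CN}. Prequantisations coming from subcritical polarisations are non-orderable by \cite{HS}. Theorem \ref{thm:sphere} needs no such polarisation, and it imposes no relation between the rank of $E$ and the dimension of $Z$.

\subsection*{Contact systolic inequalities}

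Suppose that $\partial V$ carries a contractible positive loop, with Hamiltonian $h$ with respect to $\alpha$. The $L^\infty$-systolic inequality of \cite{AFM2} then states that every contact form $f\alpha$ has a closed Reeb orbit, contractible in $V$, of period at most
\[
\max f\cdot\int_0^1\max h_t\,dt .
\]
Theorem \ref{thm:displace} shows that this argument can only apply when $V\times T^*S^1$ is displaceable. Corollary \ref{cor:stable} shows that, up to stabilisation, there is no further restriction. So the reach of contractible positive loops in the fillable case is stably the same as that of displacement arguments.

\medskip
Section \ref{sec:prelim} collects the tools. Theorems \ref{thm:product} and \ref{thm:displace} are proved in Section \ref{sec:products}, Theorem \ref{thm:general} in Section \ref{sec:general}, and Theorem \ref{thm:sphere} in Section \ref{sec:sphere}.

\section{Preliminaries}\label{sec:prelim}

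Throughout, $S^1=\R/\Z$, and Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$. On a Liouville manifold or a symplectisation we write $v\mapsto s\cdot v$ for the time-$(\log s)$ map of the Liouville flow. A function is \emph{homogeneous} if $H(s\cdot v)=sH(v)$. Homogeneous functions satisfy $\lambda(X_H)=H$.

Contact isotopies of $M$ are the same as Hamiltonian isotopies of $SM$ generated by homogeneous functions, and we use the two descriptions interchangeably. A contact form $\alpha$ corresponds to a positive homogeneous function, namely the one generating its Reeb flow. The contact Hamiltonian with respect to $\alpha$ is the restriction of the homogeneous Hamiltonian to the level set where this function equals $1$.

\begin{defn}\label{defn:groups}
We use three classes of Hamiltonians $H=\{H_t\}_{t\in[0,1]}$.
\begin{enumerate}
\item[(a)] Compactly supported Hamiltonians on a connected exact symplectic manifold $V$ of positive dimension.
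\item[(b)] Hamiltonians on a Liouville manifold $V$ which are homogeneous outside a compact set.
\item[(c)] Homogeneous Hamiltonians on $SM$ whose support projects to a compact subset of $M$.
\end{enumerate}
We denote the flow of $H$ by $\phi^H_t$. We write $[H]$ for its class modulo smooth deformations of $H$, within the given class, which fix the time-one map. These classes form groups, denoted by $\cH_c(V)$, $\cH(V)$ and $\cG(M)$ respectively.
\end{defn}

Thus $\cG(M)$ is the universal cover of the identity component of the group of compactly supported contactomorphisms. For a Liouville manifold there is a natural homomorphism $\cH_c(V)\to\cH(V)$. In all three groups
\begin{equation}\label{eq:rules}
\begin{aligned}
[H][K]&=[H_t+K_t\circ(\phi^H_t)^{-1}],\\
[H]^{-1}[K]&=[(K_t-H_t)\circ\phi^H_t],\\
\psi[H]\psi^{-1}&=[H_t\circ\psi^{-1}].
\end{aligned}
\end{equation}
If $K_{s,t}$ is a family of Hamiltonians with flows $\phi_{s,t}$, then for fixed $t$ the isotopy $s\mapsto\phi_{s,t}$ is generated by the Hamiltonian $P_{s,t}$ determined by
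\begin{equation}\label{eq:variation}
P_{s,t}(\phi_{s,t}(v))=\int_0^t(\partial_sK_{s,t'})(\phi_{s,t'}(v))\,dt'.
\end{equation}
It belongs to the same class as $K_{s,t}$.

We write $f\preceq g$ if $f^{-1}g=[K]$ for some $K\ge0$. This relation is reflexive and transitive, but it need not be antisymmetric. We will use the following rules constantly.

\begin{lem}\label{lem:order} $ $
\begin{enumerate}
\item The relation $\preceq$ is preserved by conjugation. If $f\preceq g$ and $f'\preceq g'$, then $ff'\preceq gg'$.
\item If $H\le K$, then $[H]\preceq[K]$.
\item Suppose $H$ and $K$ are autonomous and Poisson commute. Then $[H][K]=[H+K]$. If moreover $[H]\preceq[K]$, then there is a contractible loop whose Hamiltonian is at least $H-K$ everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:rules}, the classes of non-negative Hamiltonians form a semigroup which is invariant under conjugation. This gives (1). Statement (2) and the first half of (3) can be read off from \eqref{eq:rules}.

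If $[H]\preceq[K]$, then $[H-K][P]=1$ for some $P\ge0$. After reparametrising time we may assume that $P_t$ vanishes for $t$ near $0$ and $1$. Then $\phi^{H-K}_t\phi^P_t$ is a smooth contractible loop, and its Hamiltonian is $H-K+P_t\circ(\phi^{H-K}_t)^{-1}\geq H-K$.
\end{proof}

In particular, a closed contact manifold is non-orderable as soon as $[h]\preceq[h/2]$ for some positive autonomous contact Hamiltonian $h$.

On a Liouville manifold or a symplectisation, conjugation by $v\mapsto s\cdot v$ takes the flow of $H$ to the flow of
\begin{equation}\label{eq:rescale}
(\cR_sH)(v):=s\,H(s^{-1}\cdot v).
\end{equation}
Hence $[H]\mapsto[\cR_sH]$ is an automorphism which preserves $\preceq$.

\begin{lem}[Lifting]\label{lem:lift}
Let $(\Gamma,\alpha)$ be a closed contact manifold with Reeb flow $\theta$, and let $F$ be a Hamiltonian of class \emph{(a)} or \emph{(b)} on $(V,d\lambda)$. Regarded as a contact Hamiltonian on $(\Gamma\times V,\alpha+\lambda)$, it generates an isotopy of the form
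\[
(x,v)\mapsto\big(\theta_{f_t(v)}(x),\phi^F_t(v)\big),
\]
where $f_t$ has compact support. This isotopy preserves the contact form, and its time-one map depends only on $\phi^F_1$. In particular, we obtain a homomorphism $\cH_c(V)\to\cG(\Gamma\times V)$ which preserves $\preceq$.
\end{lem}

\begin{proof}
The contact vector field of $F$ is $X_F+(F-\lambda(X_F))R_\alpha$, and it preserves $\alpha+\lambda$. Its flow has the stated form, with $f_t=\int_0^t(F_{t'}-\lambda(X_{F_{t'}}))\circ\phi^F_{t'}\,dt'$. This function has compact support and satisfies $df_t=\lambda-(\phi^F_t)^*\lambda$. Since $V$ is connected and non-compact, $f_1$ is determined by $\phi^F_1$. Finally, the lifts preserve the contact form and cover the flows on $V$, so lifting is compatible with \eqref{eq:rules}.
\end{proof}

The next lemma is a one-sided form of Sikorav's trick, see \cite{Sik} and \cite[Section 5.6]{HZ}.

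\begin{lem}[Shortening]\label{lem:sikorav}
Let $F:V\to[0,1]$ be smooth and compactly supported. Let $\psi_1,\dots,\psi_m\in\cH_c(V)$ be generated by Hamiltonians of absolute value at most $C$, and suppose that the sets $\psi_j(\supp F)$ are pairwise disjoint. Let $G:V\to[0,1]$ be smooth, compactly supported, and equal to $1$ near the supports of $F$ and of these Hamiltonians. Then in $\cH_c(V)$,
\[
[TF]\preceq[(2mC+T/m)\,G]\qquad\text{for all }T>0 .
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:order}(2) we have $\psi_j^{\pm1}\preceq[CG]$. The functions $F_j:=F\circ\psi_j^{-1}$ have disjoint supports contained in $\{G=1\}$. Thus they commute with each other and with $G$, and $\sum_jF_j\le G$. Therefore
\[
[TF]=\prod_{j=1}^m\psi_j^{-1}\big[\tfrac TmF_j\big]\psi_j
\preceq\prod_{j=1}^m[CG]\big[\tfrac TmF_j\big][CG]
=\Big[2mCG+\tfrac Tm\sum_jF_j\Big],
\]
and the last term is $\preceq[(2mC+T/m)G]$.
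\end{proof}

We call a compact set \emph{dispersible} if, for every $m$, it has $m$ pairwise disjoint images under compactly supported Hamiltonian diffeomorphisms. If $F:V\to[0,1]$ has dispersible support, we can apply Lemma \ref{lem:sikorav} with $m\ge2/\eps$ and then take $T$ large. Thus for every $\eps>0$ there are $T>0$ and a compactly supported $G:V\to[0,1]$ such that
\begin{equation}\label{eq:disperse}
[TF]\preceq[\eps TG].
\end{equation}

\begin{lem}[Fragmentation]\label{lem:frag}
Let $W$ be a connected symplectic manifold, $A\subset W$ compact, and $O\subset W$ open and non-empty. There are compactly supported smooth functions $\rho_1,\dots,\rho_n:W\to[0,1]$, compactly supported Hamiltonian isotopies with time-one maps $\psi_1,\dots,\psi_n$, and $\tau_0>0$, with the following properties.
\begin{enumerate}
\item $\psi_i(\supp\rho_i)\subset O$ for all $i$, and $\sum_i\rho_i\ge2$ on $A$.
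\item For $0\le\tau\le\tau_0$, the Hamiltonian of $\phi^{\tau\rho_1}_t\cdots\phi^{\tau\rho_n}_t$ is non-negative, and it is at least $\tau$ on $A$.
\end{enumerate}
Consequently $[\tau F]\preceq[\tau\rho_1]\cdots[\tau\rho_n]$ for $\tau\le\tau_0$ and every $F\le1$ supported in $A$.
\end{lem}

\begin{proof}
Compactly supported Hamiltonian diffeomorphisms act transitively on $W$. So every point has a neighbourhood which one of them maps into $O$. Choose finitely many bump functions supported in such neighbourhoods, such that at each point of $A$ one of them equals $1$, and list each of them twice. This gives (1).

The Hamiltonian in (2) is
\[
\tau\sum_i\rho_i\circ\big(\phi^{\tau\rho_1}_t\cdots\phi^{\tau\rho_{i-1}}_t\big)^{-1},
\]
and the diffeomorphisms in this formula converge uniformly to the identity as $\tau\to0$.
\end{proof}

The last tool is the suspension construction, used in this way in \cite[Section 2.3]{EP}.

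\begin{lem}[Suspension]\label{lem:suspension}
Let $V$ be a Liouville manifold or a symplectisation, and consider Hamiltonians of class \emph{(b)} or \emph{(c)} respectively. If a contractible loop has a Hamiltonian which is positive on the compact set $A\subset V$ at all times, then $A\times S^1$ is displaceable in $V\times T^*S^1$.
\end{lem}

\begin{proof}
Let $\phi_{s,t}$, for $(s,t)\in[0,1]\times S^1$, be a family of loops based at the identity, joining the constant loop at $s=0$ to the given loop at $s=1$. Let $K_{s,t}$ be their Hamiltonians, and define $P_{s,t}$ by \eqref{eq:variation}. Since $\phi_{s,1}=\id$ for all $s$, the function $P_{s,1}$ is locally constant, and hence zero. So $P_{s,t}$ is $1$-periodic in $t$. Differentiating \eqref{eq:variation} with respect to $t$ gives
\[
(\partial_tP_{s,t})(\phi_{s,t}(v))=\tfrac{d}{ds}K_{s,t}(\phi_{s,t}(v)).
\]
Use coordinates $(t,y)$ on $T^*S^1$. By this identity, the $s$-dependent Hamiltonian $(v,t,y)\mapsto P_{s,t}(v)$ has a time-one map which sends
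\[
(v,t,0)\mapsto\big(\phi_{1,t}(v),\,t,\,-K_{1,t}(\phi_{1,t}(v))\big).
\]
If $\phi_{1,t}(v)\in A$, then the last coordinate is non-zero. So $A\times S^1$ is displaced. Cutting off the Hamiltonian away from the trace of $A\times S^1$ makes it compactly supported.
\end{proof}

\section{Products}\label{sec:products}

We fix once and for all a smooth function $u:[0,\infty)\to[0,1]$ with $u=1$ on $[0,1]$ and $u=0$ on $[2,\infty)$.

A \emph{radial function} on a Liouville manifold $V$ is a homogeneous function $a:V\to[0,\infty)$ which vanishes on the core and is smooth and positive elsewhere. It is continuous and proper. The hypersurface $\{a=1\}$ is a copy of $\partial V$, on which $\lambda$ restricts to a contact form. Functions such as $u(a)$ are smooth, since they are constant near the core.

The following property is what the two hypotheses of Theorem \ref{thm:product} have in common.

\begin{defn}\label{defn:short}
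A Liouville manifold $V$ is \emph{short} if it has a radial function $a$ such that for every $\eps>0$ there are $T>0$ and $R\ge2$ with
\begin{equation}\label{eq:short}
[T\,u(a)]\preceq[\eps T\,u(a/R)]\qquad\text{in }\cH(V).
\end{equation}
\end{defn}

\begin{prop}\label{prop:short}
If $V$ is displaceable, or if $\partial V$ is non-orderable, then $V$ is short.
\end{prop}

\begin{proof}
Fix a radial function $a$.

Suppose first that $V$ is displaceable. A diffeomorphism which displaces the core also displaces $\{a\le\delta\}$ for some $\delta>0$. Conjugating it by the Liouville flow shows that every compact subset of $V$ is displaceable. By induction on the number of copies, every compact subset is dispersible. Apply \eqref{eq:disperse} to $F=u(a)$, and choose $R$ so large that $G\le u(a/R)$. This gives \eqref{eq:short}.

Now suppose that $\partial V$ is non-orderable. Choose a family of loops of contactomorphisms joining the constant loop to a positive one. Let $K_{s,t}$ be their homogeneous Hamiltonians on $V\setminus L_V$. The Hamiltonians $(1-u(a))K_{s,t}$ extend by zero to Hamiltonians of class (b) on $V$. Outside a compact set their flows agree with the given loops, so their time-one maps are compactly supported.

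As $s$ runs from $0$ to $1$, these time-one maps form a compactly supported isotopy. Let $P$ be its Hamiltonian, given by \eqref{eq:variation}. Outside a compact set $P$ is homogeneous and has zero Hamiltonian vector field, so it vanishes there. Writing $K_t:=(1-u(a))K_{1,t}$, we have
\[
[K]=[P]\quad\text{in }\cH(V),\qquad K\ge0,\qquad K\ge c\,a\ \text{ on }\{a\ge2\},\qquad |P|\le C,
\]
for some constants $c,C>0$.

Apply Lemma \ref{lem:frag} to $V$, with $A=\{a\le2\}$ and $O=\{a>1\}$, and put $\tau:=\min\{\tau_0,c\}$. Choose $R\ge2$ such that $\{a<R\}$ contains the supports of $P$ and of all the $\psi_i$. For $0<s\le\frac12$ the rescaled Hamiltonian $\cR_sK$ is non-negative, and it is at least $c$ on $O$. Also $\cR_sP\le sC\,u(a/R)$. Hence
\[
[\tau\rho_i\circ\psi_i^{-1}]\preceq[\cR_sK]=[\cR_sP]\preceq[sC\,u(a/R)].
\]
The function $u(a/R)$ is invariant under $\psi_i$. So after conjugation we get $[\tau\rho_i]\preceq[sC\,u(a/R)]$, and therefore
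\[
[\tau u(a)]\preceq[\tau\rho_1]\cdots[\tau\rho_n]\preceq[nsC\,u(a/R)].
\]
The numbers $\tau$, $n$ and $C$ do not depend on $s$. Choosing $s\le\eps\tau/(nC)$ gives \eqref{eq:short} with $T=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:displace}]
By Proposition \ref{prop:short}, the relation \eqref{eq:short} holds with $\eps=\frac12$. By Lemma \ref{lem:order}(3) there is a contractible loop whose Hamiltonian is at least $Tu(a)-\frac T2u(a/R)$. This function equals $T/2$ on $L_V$. Lemma \ref{lem:suspension} now displaces $L_V\times S^1$, which is the core of $V\times T^*S^1$.
\end{proof}

Let $V$ and $W$ be Liouville manifolds with radial functions $a$ and $b$, and put $M:=\partial(V\times W)$. Its symplectisation is
\[
SM=(V\times W)\setminus(L_V\times L_W).
\]
We regard $a$ and $b$ as homogeneous functions on $SM$. The open subset $\{b>0\}$ is the symplectisation of the contact manifold $\{b=1\}=V\times\partial W$. Likewise $\{a>0\}$ is the symplectisation of $\{a=1\}=\partial V\times W$. Both subsets are dense, because a compact set invariant under the Liouville flow has measure zero.

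\begin{lem}\label{lem:twolifts}
There are homomorphisms $\cH(V)\to\cG(M)$ and $\cH(W)\to\cG(M)$ preserving $\preceq$, given on Hamiltonians by $F\mapsto F^V$ and $G\mapsto G^W$, where
\[
F^V(v,w):=b(w)\,F\big(b(w)^{-1}\cdot v\big),\qquad
G^W(v,w):=a(v)\,G\big(a(v)^{-1}\cdot w\big).
\]
The flow of $G^W$ preserves $a$, and on $\{a=1\}$ it covers the flow of $G$. If $G$ has compact support, this flow is the identity near $\{a=0\}$.
\end{lem}

\begin{proof}
By symmetry it is enough to consider $G^W$. On $\{a>0\}$ it is the homogeneous extension of the contact Hamiltonian $G$ on $\partial V\times W$. Let $G_\infty$ be the homogeneous function which agrees with $G$ outside a compact set. Where $b/a$ is large we have $G^W(v,w)=G_\infty(w)$. So $G^W$ extends smoothly to all of $SM$, and it vanishes near $\{a=0\}$ if $G$ has compact support. The remaining assertions hold on $\{a>0\}$ by Lemma \ref{lem:lift}, and on $SM$ by continuity.
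\end{proof}

In view of Proposition \ref{prop:short}, the following result implies Theorem \ref{thm:product}.

\begin{thm}\label{thm:main}
If $V$ is short, then $\partial(V\times W)$ is non-orderable for every Liouville manifold $W$.
\end{thm}

\begin{proof}
The order in which the constants are chosen is important, so we proceed in four steps.

\medskip
\noindent\textbf{Step 1: Choices on $W$.}
Fix a radial function $b$ on $W$. Apply Lemma \ref{lem:frag} with $A=\{b\le2\}$ and $O=\{b>1\}$, obtaining $n$, $\rho_i$, $\psi_i$ and $\tau_0$. Since the $\psi_i$ are compactly supported, there is $B\ge0$ such that
\begin{equation}\label{eq:B}
b\circ\psi_i\le b+B\qquad\text{for all }i.
\end{equation}
Choose $\eps>0$ with
\begin{equation}\label{eq:eps}
\big(1+n(2+B)\big)\,\eps\le\tfrac12 .
\end{equation}
None of these choices involves $V$.

\medskip
\noindent\textbf{Step 2: Choices on $V$.}
Let $a_0$ be a radial function as in Definition \ref{defn:short}, and let $T$ and $R$ be the constants belonging to $\eps$. Choose $s>0$ so small that $\tau:=sT\le\tau_0$, and work from now on with the radial function $a:=a_0/s$. Since $\cR_s(u(a_0))=s\,u(a)$, applying $\cR_s$ to \eqref{eq:short} gives
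\begin{equation}\label{eq:shorttau}
[\tau u(a)]\preceq[\eps\tau\,u(a/R)]\qquad\text{in }\cH(V).
\end{equation}
Consider the smooth homogeneous functions
\[
p:=u(a)^V=b\,u(a/b),\qquad q:=u(b)^W=a\,u(b/a),\qquad h:=p+q
\]
on $SM$. The functions $p$ and $q$ Poisson commute, because $a$ and $b$ do so on the dense set where both are positive. We have $p=b$ where $a\le b$, and $q=a$ where $b\le a$. Thus
\begin{equation}\label{eq:h}
\max\{a,b\}\le h\le a+b .
\end{equation}
In particular $h$ is a positive contact Hamiltonian on $M$. Since $u(a/R)^V\le b\le h$, Lemma \ref{lem:twolifts} turns \eqref{eq:shorttau} into
\begin{equation}\label{eq:p}
[\tau p]\preceq[\eps\tau h]\qquad\text{in }\cG(M).
\end{equation}

\medskip
\noindent\textbf{Step 3: The estimate for $q$.}
As $\tau\le\tau_0$, Lemmas \ref{lem:frag} and \ref{lem:twolifts} give
\begin{equation}\label{eq:qfrag}
[\tau q]\preceq[\tau\rho_1^W]\cdots[\tau\rho_n^W].
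\end{equation}
Let $\Psi_i\in\cG(M)$ be the lift of $\psi_i$. The function $\rho_i\circ\psi_i^{-1}$ is at most $1$ and is supported in $\{b>1\}$. On $\{a=1,\ b>1\}$ we have $p=b>1$. By homogeneity $(\rho_i\circ\psi_i^{-1})^W\le p$ everywhere, and so by \eqref{eq:p}
\[
\Psi_i\,[\tau\rho_i^W]\,\Psi_i^{-1}=[\tau(\rho_i\circ\psi_i^{-1})^W]\preceq[\tau p]\preceq[\eps\tau h].
\]
Conjugating back, we find $[\tau\rho_i^W]\preceq[\eps\tau\,h\circ\Psi_i]$.

Now $\Psi_i$ preserves $a$ and covers $\psi_i$ on $\{a=1\}$. By \eqref{eq:B} and homogeneity, $b\circ\Psi_i\le b+Ba$ on $SM$. Together with \eqref{eq:h} this gives
\[
h\circ\Psi_i\le a+b+Ba\le(2+B)\,h .
\]
Inserting this in \eqref{eq:qfrag} we obtain
\begin{equation}\label{eq:q}
[\tau q]\preceq[n(2+B)\,\eps\tau h].
\end{equation}

\medskip
\noindent\textbf{Step 4: The loop.}
By \eqref{eq:p}, \eqref{eq:q} and \eqref{eq:eps},
\[
[\tau h]=[\tau p][\tau q]\preceq\big[(1+n(2+B))\,\eps\tau h\big]\preceq[\tfrac12\tau h].
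\]
Lemma \ref{lem:order}(3) provides a contractible loop of contactomorphisms of $M$ whose Hamiltonian is at least $\frac12\tau h>0$.
\end{proof}

\section{Arbitrary contact manifolds}\label{sec:general}

In this section we prove Theorem \ref{thm:general}. In a symplectisation, displacing one compact set says nothing about larger ones. So we first need another way to produce many disjoint copies of a set.

\begin{lem}\label{lem:packing}
Let $A$ be a displaceable compact subset of a symplectic manifold $V$. Then $A\times S^1\times[-1,1]$ is dispersible in $V\times T^*S^1$.
\end{lem}

\begin{proof}
Let $\psi_s$ be a compactly supported isotopy, generated by $H_s$, with $\psi_1(A)\cap A=\emptyset$. Choose $\rho\in C_c^\infty(V)$ equal to $0$ on $A$ and to $1$ on $\psi_1(A)$. Choose disjoint closed arcs $I_0,I_1\subset S^1$ and a smooth function $\chi:S^1\to[0,1]$ with $\chi=j$ on $I_j$.

Use coordinates $(t,y)$ on $T^*S^1$. The Hamiltonian $\chi(t)H_{s\chi(t)}(v)$ has a time-one map $\Psi$ whose first two components are $(\psi_{\chi(t)}(v),t)$. Put $A':=\Psi(A\times S^1\times[-1,1])$. On $A'$ we have $\rho=j$ whenever $t\in I_j$.

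Let $\beta_j$ be a smooth function on $S^1$ which is supported in $I_j$ and has integral one. There are functions $f,g:S^1\to\R$ with $f'=1-\beta_1$ and $g'=\beta_1-\beta_0$. The Hamiltonian $F(v,t,y):=f(t)+g(t)\rho(v)$ satisfies
\[
\partial_tF=1-\beta_1(1-\rho)-\beta_0\,\rho=1\qquad\text{on }A'.
\]
Its flow preserves $t$ and $\rho$, and hence also $\partial_tF$. So along every trajectory starting in $A'$ the coordinate $y$ decreases with unit speed. As $A'$ is compact, its images at sufficiently widely spaced times are pairwise disjoint. For any finite number of these images the Hamiltonians can be cut off so as to have compact support.
\end{proof}

Write $N_k:=N\times T^*T^k$, with coordinates $(q,p)$ on $T^*T^k$ and contact form $\alpha_k:=\alpha+p\,dq$. The map $(r,x,q,p)\mapsto(r,x,q,rp)$ identifies $SN_k$ with $SN\times T^*T^k$. It takes $\{r=1,\ p=0\}$ to $N\times T^k$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
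Part (1) is Lemma \ref{lem:suspension} for $V=SN_k$ and $A=\{r=1,\ p=0\}$. For part (2) we follow the proof of Theorem \ref{thm:main}, with $SN_{k+1}$ in place of $V$ and with $W=T^*S^1$.

\medskip
\noindent\textbf{Step 1: Choices.}
Some compact neighbourhood of $N\times T^k$ is displaceable. By Lemma \ref{lem:packing} there is $\eta\in(0,1)$ such that
\[
\{|r-1|\le\eta,\ |p|\le\eta\}\subset SN_{k+1}
\]
is dispersible. Choose a function $F=\beta(r)\kappa(p)$ supported in this set, where $\beta$ and $\kappa$ take values in $[0,1]$, $\kappa(0)=1$, and $\beta=1$ on $[1-\frac\eta2,1]$.

On $W=T^*S^1$ use the Liouville form $y\,dz$. Apply Lemma \ref{lem:frag} with
\[
A=\{|y|\le2\},\qquad O=\{y>1,\ 1/y>1-\tfrac\eta2\}.
\]
Choose $B\ge0$ with $|y|\circ\psi_i\le|y|+B$ for all $i$, and $\eps>0$ with $n\eps(1+B)<1$. Let $T$ and $G$ be given by \eqref{eq:disperse} for $F$ and $\eps$. Finally choose $s>0$ with $\tau:=sT\le\tau_0$.

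We equip $N_{k+2}=N_{k+1}\times W$ with the contact form $s\alpha_{k+1}+y\,dz$, and take all contact Hamiltonians with respect to it. The diffeomorphism $y\mapsto sy$ identifies this contact structure with the original one and preserves $N\times T^{k+2}$. So it is enough to prove the assertion for this form.

\medskip
\noindent\textbf{Step 2: The estimate in the end of $W$.}
On $\{y>0\}$ the contact form equals $y\,(dz+r\alpha_{k+1})$, where $r:=s/y$. Thus this open set is contactomorphic to $S^1\times SN_{k+1}$. Apply $\cR_s$ to \eqref{eq:disperse}, and lift the result by Lemma \ref{lem:lift} with $\Gamma=S^1$. Since $r/s=1/y$, we obtain
\begin{equation}\label{eq:end}
[\tau\,y\,\beta(1/y)\,\kappa]\preceq[\eps\tau\,\widetilde G]\qquad\text{in }\cG(N_{k+2}).
\end{equation}
Here $\widetilde G:=y\,G(1/y,\cdot)$ is compactly supported in $\{y>0\}$ and satisfies $0\le\widetilde G\le|y|$. Note that $y\,\beta(1/y)\ge1$ on $O$.

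\medskip
\noindent\textbf{Step 3: Fragmentation.}
We now use Lemma \ref{lem:lift} with $(\Gamma,s\alpha)=(N,s\alpha)$ and the exact symplectic manifold $T^*T^{k+1}\times W$. On the latter, the flow of $\tau\kappa\rho_i$ preserves $p$, and moves the $W$-coordinate by the flow of $\tau\kappa(p)\rho_i$. We apply Lemma \ref{lem:frag}(2) for each value of $p$, with $\tau\kappa(p)\le\tau_0$ in place of $\tau$. This gives
\begin{equation}\label{eq:genfrag}
[\tau\kappa\,u(|y|)]\preceq[\tau\kappa\rho_1]\cdots[\tau\kappa\rho_n].
\end{equation}

By the formula in Lemma \ref{lem:lift}, each $\psi_i$ lifts to a diffeomorphism $\Psi_i$ of $N_{k+2}$ which preserves the contact form and the coordinate $p$. It need not be compactly supported, but conjugation by it is still an automorphism of $\cG(N_{k+2})$ preserving $\preceq$. As $\rho_i\circ\psi_i^{-1}$ is at most $1$ and is supported in $O$, the relation \eqref{eq:end} yields
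\[
\Psi_i\,[\tau\kappa\rho_i]\,\Psi_i^{-1}\preceq[\eps\tau\widetilde G],
\qquad\text{that is,}\qquad
[\tau\kappa\rho_i]\preceq[\eps\tau\,\widetilde G\circ\Psi_i].
\]
The functions $\widetilde G\circ\Psi_i$ are compactly supported and are bounded above by $|y|+B$. For large $R$ they are therefore all bounded above by
\[
Q:=(1+B+y^2)\;u\big((|p|^2+y^2)/R\big).
\]
With \eqref{eq:genfrag} we conclude that $[\tau\kappa\,u(|y|)]\preceq[n\eps\tau Q]$.

Both sides are generated by functions of $(p,y)$ alone, and such functions commute. By Lemma \ref{lem:order}(3) there is a contractible compactly supported loop with Hamiltonian at least $\tau(\kappa\,u(|y|)-n\eps Q)$. On $N\times T^{k+2}=\{p=0,\ y=0\}$ this function equals $\tau(1-n\eps(1+B))$, which is positive.
\end{proof}

\section{Sphere bundles}\label{sec:sphere}

In this section we prove Theorem \ref{thm:sphere}. Write $M_k:=S(E\otimes L^k)$, let $\ell\ge2$ be the rank of $E$, and let $2d$ be the dimension of $Z$. We denote by $a$ the homogeneous Hamiltonian on $SM_k$ which generates the periodic Reeb flow. A function $f$ on $Z$ then determines the homogeneous Hamiltonian $fa$.

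Fix a Darboux ball $D=\{x\in\C^d\mid\pi|x|^2<R\}$ which is relatively compact in a larger one, and put $D':=\{\pi|x|^2<R/8\}$. We are free to choose the connection on $E$, and we take it to be trivial over $D$. The key point is an estimate over $D'$ which is uniform in $k$.

\begin{lem}\label{lem:local}
For every integer $m\ge1$ there is a constant $C_m$, independent of $k$, with the following property. For every smooth $\rho:Z\to[0,1]$ supported in $D'$ and every $T>0$,
\[
[T\rho a]\preceq[(C_m+4T/m)\,a]\qquad\text{in }\cG(M_k).
\]
\end{lem}

\begin{proof}
Let $\lambda_0$ denote the standard radial Liouville form on a complex vector space. Over $D$, the manifold $M_k$ is $\{\pi|z|^2=1\}\times D\subset\C^\ell\times\C^d$, with contact form $\lambda_0(z)+k\lambda_0(x)$. The map $(r,z,x)\mapsto(\sqrt r\,z,\sqrt{rk}\,x)$ identifies the symplectisation of this region with the cone
\[
\{(z,w)\in\C^\ell\times\C^d\mid c<a\},\qquad a=\pi|z|^2,\qquad c:=\frac{\pi|w|^2}{kR},
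\]
equipped with $\lambda_0$. The part lying over $D'$ is $\{c<a/8\}$.

For $j=1,2$ put $a_j:=\pi|z_j|^2$ and $a_j':=a-a_j$, and define
\[
f_j:=a_j'\;u(a_j/a_j')\;u(4c/a_j').
\]
These functions are smooth, homogeneous and supported in $\{c\le a/2\}$, and they Poisson commute. At every point, $a_j\le a/2$ for at least one $j\in\{1,2\}$. If in addition $c<a/8$, then $f_j=a_j'\ge a/2$ for this $j$. Therefore
\begin{equation}\label{eq:f12}
\rho a\le2f_1+2f_2 .
\end{equation}

The hypersurface $\{a_j'=1,\ c<1\}$ lies in the cone, so it represents an open subset of $M_k$. As a contact manifold it is $S^{2\ell-3}\times V$, where $V:=\C\times\{c<1\}$ and $z_j$ is the coordinate on $\C$. On this hypersurface $f_j$ is the lift, in the sense of Lemma \ref{lem:lift}, of the function $F:=u(a_j)\,u(4c)$ on $V$.

Choose compactly supported Hamiltonians $H_1,\dots,H_m$ on $\C$ whose time-one maps take the disc $\{a_j\le2\}$ to pairwise disjoint sets. Let $C$ be a bound on their absolute values. It depends only on $m$. Choose a cutoff function $\chi:[0,1)\to[0,1]$ which has compact support and equals $1$ near $[0,\frac12]$. The flow of $H_i(z_j)\chi(c)$ preserves $c$, and on $\{c\le\frac12\}$ it acts on $z_j$ by the flow of $H_i$. So the time-one maps of these $m$ Hamiltonians take $\supp F$ to pairwise disjoint sets.

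We apply Lemma \ref{lem:sikorav} and lift the result. The lift of the function $G$ in that lemma is at most $a_j'\le a$, so
\[
[2Tf_j]\preceq[(2mC+2T/m)\,a].
\]
Multiplying the relations for $j=1,2$ and using \eqref{eq:f12} proves the lemma, with $C_m=4mC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Apply Lemma \ref{lem:frag} to $Z$, with $A=Z$ and $O=D'$. We obtain functions $\rho_1,\dots,\rho_n$, and diffeomorphisms $\psi_i$ generated by Hamiltonians $H^i$. Put $m:=16n$ and choose $T\ge4nC_m$, so that
\begin{equation}\label{eq:half}
n\,(C_m+4T/m)\le T/2 .
\end{equation}
All these choices are independent of $k$.

For a function $f$ on $Z$, the flow of $fa$ preserves $a$ and covers the Hamiltonian flow of $\pi^*f$ on $(\PP(E),\omega_k)$. The Hamiltonian vector field of $\pi^*f$ is tangent to the $\sigma$-orthogonal complement of the fibres, and on this distribution $\omega_k/k=\pi^*\omega+\sigma/k$. As $k\to\infty$, the vector field of $k\pi^*f$ therefore converges uniformly to the horizontal lift of $X_f$. For large $k$ this has two consequences.

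First, the flow of $T\rho_ia$ moves the projection of a point to $Z$ by a distance $O(1/k)$ in time one. Since $\sum_i\rho_i\ge2$, the product of these $n$ flows has Hamiltonian at least $Ta$. Thus
\begin{equation}\label{eq:spherefrag}
[Ta]\preceq[T\rho_1a]\cdots[T\rho_na].
\end{equation}

Second, let $\Psi_i\in\cG(M_k)$ be generated by $kH^ia$. It preserves $a$, and its effect on the projection to $Z$ is uniformly close to $\psi_i$. So for large $k$ it maps the part of $M_k$ over $\supp\rho_i$ into the part over a compact subset of $D'$. Hence $(\rho_ia)\circ\Psi_i^{-1}\le\rho a$ for some $\rho:Z\to[0,1]$ supported in $D'$. We apply Lemma \ref{lem:local} and conjugate by $\Psi_i^{-1}$. As $\Psi_i$ preserves $a$, this gives
\[
[T\rho_ia]\preceq[(C_m+4T/m)\,a].
\]
Together with \eqref{eq:spherefrag} and \eqref{eq:half} we obtain $[Ta]\preceq[\frac12Ta]$. By Lemma \ref{lem:order}(3), $M_k$ carries a contractible positive loop.
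\end{proof}

\end{document}
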